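\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Mackey Products of Abelian Varieties over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

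\begin{abstract}
We study the Mackey product of abelian varieties over a $p$-adic field, which is the group generated by symbols of points subject only to the projection formula. For abelian varieties with split semistable reduction, and in particular with good reduction, we prove that a product of two factors is finite modulo every integer, and that a product of three or more factors is divisible. This removes the ordinarity hypothesis from a finiteness theorem of Raskind and Spiess. We also show that splitness cannot be dropped: over every $p$-adic field there is a semistable abelian variety whose higher Mackey powers are all infinite modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}

The Chow group of zero-cycles on a smooth, projective variety over a $p$-adic field $K$ is expected to be finite modulo every positive integer $n$; see \cite{ct}. For $n$ prime to $p$, this is the subject of the finiteness theorem of Saito and Sato \cite{saitosato}. The $p$-part has been studied mostly for products of curves. If $C_1,\ldots,C_d$ are smooth, projective, geometrically connected curves with rational points, and $J_i$ is the Jacobian of $C_i$, then Raskind and Spiess \cite{rs} construct an isomorphism
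\begin{equation}\label{decomposition}
\CH_0(C_1\times\cdots\times C_d)\simeq \Z\oplus\bigoplus_{r\geq 1}\ \bigoplus_{i_1<\cdots<i_r} S(K;J_{i_1},\ldots,J_{i_r}),
\end{equation}
where $S(K;A_1,\ldots,A_r)$ denotes the $K$-group of Somekawa \cite{somekawa}.

Somekawa's group is generated by multilinear symbols $\{x_1,\ldots,x_r\}_L$, where $L/K$ is finite and $x_i\in A_i(L)$. There are two families of relations, the projection formula and Weil reciprocity. Imposing only the first gives the \textit{Mackey product} (see \cite{kahn}), which we denote by $P(K;A_1,\ldots,A_r)$. It surjects onto Somekawa's group, and it depends only on the Galois modules $A_i(\bar{K})$.

Raskind and Spiess obtain their finiteness theorem by bounding this larger group modulo $n$. They make two assumptions: the $A_i$ have split semistable reduction, and the abelian parts of the reductions are ordinary. For elliptic curves, Hiranouchi \cite{hiranouchi} and Gazaki and Leal \cite{gazakileal} extended the method to allow one supersingular factor. These arguments use the fact that the norms from a cyclic extension of degree $p$ have index at most $p$ in the units. For a supersingular formal group the corresponding index is unbounded, and as far as we know the finiteness of the Mackey product modulo $p$ has remained open even for two supersingular elliptic curves.

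We decide whether each of the two assumptions is needed. Ordinarity is not:

\medskip
\noindent \textbf{Theorem \ref{main}.} Let $A_1,\ldots,A_r$ be abelian varieties over $K$ with split semistable reduction. If $r=2$, then $P(K;A_1,A_2)/n$ is finite for all $n\geq 1$. If $r\geq 3$, then $P(K;A_1,\ldots,A_r)$ is divisible. \hfill\qed
\medskip

The same assertions follow for Somekawa's groups, and (\ref{decomposition}) then gives the finiteness of $\CH_0/n$ for the corresponding products of curves. Splitness, on the other hand, cannot be dropped:

\medskip
\noindent \textbf{Theorem \ref{infinite}.} Over every $p$-adic field $K$ there is an abelian variety $A$ of dimension $p-1$, with semistable reduction, such that the $r$-fold product $P(K;A,\ldots,A)/p$ is infinite for all $r\geq 2$. \hfill\qed
\medskip

For $p=2$ we deduce that $P(K;A,A)/2\rightarrow S(K;A,A)/2$ has infinite kernel, so Weil reciprocity does not follow from the projection formula even modulo $p$.

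Raskind and Spiess conjecture that Somekawa's group is the direct sum of a finite group and a divisible group whenever $r\geq2$. We do not prove this conjecture. For $r=2$ we do not bound the order of $P(K;A_1,A_2)/n$ independently of $n$, and Theorem \ref{infinite} shows that the general case cannot be reached through Mackey products alone.

The proof of Theorem \ref{main} begins, as in \cite{kawachi} and \cite{hiranouchi}, with a reduction to steps of the unit filtration on $L^\times/p$. We then use many wild extensions with very small different $\delta$. Writing a unit as a norm from such an extension lowers its level by $\delta$, while restricting a unit raises its level by $\delta$ modulo $p^{th}$ powers. With three factors this is a net gain, and the product vanishes. With two factors we show, using the projection formula alone, that near its highest level any pairing has the form $(1+x,1+y)\mapsto\phi(y\,dx)$. This is analogous to the description of the unit filtration on Milnor $K$-groups by Bloch and Kato \cite{blochkato}. It allows us to carry the highest level from one field to another, and so to reduce to a single tame extension of $K$.

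\subsection{Notation}

Throughout, $K$ is a finite extension of $\Q_p$, and $L$ and $M$ denote finite extensions of $K$. We write $\cO_L$ for the ring of integers of $L$, and fix a uniformizer $\pi_L$. The valuation $v$ is always normalized by $v(p)=1$. For a real number $s$, the symbol $O(s)$ stands for an element of valuation at least $s$. We put
$$
I_L^s=\{x\in L: v(x)\geq s\},\qquad U_L^s=1+I_L^s\quad (s>0),\qquad p^*=\frac{p}{p-1}.
$$
Recall that $U^s_L$ consists of $p^{th}$ powers when $s>p^*$. For an abelian group $B$, we write $B[n]$ and $B/n$ for its $n$-torsion and for $B/nB$.

If $\mathfrak{D}_{M/L}$ is the different of $M/L$, the \textit{logarithmic different} is the number
$$
\delta(M/L)=v(\mathfrak{D}_{M/L})+v(\pi_M)-v(\pi_L).
$$
It is non-negative and additive in towers, and it vanishes exactly when $M/L$ is tame; see Chapter III of \cite{serre}.

An abelian variety has \textit{split semistable reduction} if the identity component of the special fiber of its N\'eron model is an extension of an abelian variety by a split torus.

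\section{Extensions with Small Different}

This section collects the facts about local fields that we need. They describe how the level of a unit changes in an extension, and they provide a supply of extensions in which it changes very little.

\subsection{Traces and Norms}

\begin{lemma}\label{trace}
Let $\delta=\delta(M/L)$. Then:
\begin{itemize}
\item[(i)] $v(\Tr_{M/L}x)\geq v(x)+\delta$ for all $x\in M$,
\item[(ii)] there is an element $\tau\in M$ with $\Tr_{M/L}\tau=1$ and $v(\tau)=-\delta$,
\item[(iii)] and $U_L^s\subseteq \Nm_{M/L}(U_M^{s-\delta})$ for all $s>2\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The largest fractional ideal of $M$ whose trace lies in $\pi_L\cO_L$ is $\pi_L\mathfrak{D}_{M/L}^{-1}=\{x: v(x)>-\delta\}$. Thus an element of trace $1$ has valuation at most $-\delta$, and scaling by $L^\times$ gives (i). It also follows that $\Tr(I_M^{-\delta})=\cO_L$, which gives (ii).

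For $y\in I_L^s$ we have $\Nm(1+y\tau)=1+y+O(2s-2\delta)$. Hence $U_L^s\subseteq \Nm(U_M^{s-\delta})\,U_L^{s+(s-2\delta)}$, and (iii) follows by successive approximation.
\end{proof}

\begin{lemma}\label{kill}
Let $x\in U_L^s$ with $s\leq p^*$. Then $x$ is a $p^{th}$ power in some extension $M/L$ with $\delta(M/L)\leq 1-s/p^*$.
\end{lemma}

\begin{proof}
We may assume that $x$ is not a $p^{th}$ power in $L$, so that $M=L(x^{1/p})$ has degree $p$. Let $w=x^{1/p}-1$. The Newton polygon of $(1+T)^p-x$ shows that $v(w)\geq s/p$. Since $\Tr(w^{p-1})=\pm p$, Lemma \ref{trace} (i) gives $1\geq (p-1)s/p+\delta(M/L)$.
\end{proof}

\subsection{An Approximate Derivation}

Every $x\in L$ has an expansion $x=\sum_n[x_n]\pi_L^n$ in Teichm\"uller representatives. We define
$$
\theta_L(x)=\sum_n n[x_n]\pi_L^n .
$$
Clearly $v(\theta_Lx)\geq v(x)$.

\begin{lemma}\label{theta}
The maps $\theta_L$ have the following properties:
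\begin{itemize}
\item[(i)] If $x,y\in I_L^s$, then $\theta_L(x+y)=\theta_Lx+\theta_Ly+O(s+1)$. For all $x,y\in L$ we have $\theta_L(xy)=x\theta_Ly+y\theta_Lx+O(v(xy)+1)$. In particular $\theta_L(x^p)=O(v(x^p)+1)$.
\item[(ii)] For an extension $M/L$, the element $h=\theta_M(\pi_L)/\pi_L$ has valuation $\delta(M/L)$, and $\theta_Mx=h\theta_Lx+O(v(x)+1)$ for all $x\in L$.
\item[(iii)] If $x\in I_L^s$ and $\theta_Lx\in I_L^{s'}$ with $s'\leq s+1$, then $x=w^p+O(s')$ for some $w\in L$ with $w^p\in I_L^s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $k$ be the residue field of $L$, and let $e$ be its absolute ramification index. Teichm\"uller expansions identify $\pi_L^n\cO_L/p\pi_L^n\cO_L$ with $T^nk[[T]]/T^{n+e}k[[T]]$, compatibly with sums and products. Under this identification $\theta_L$ becomes $T\,d/dT$.

(ii) Let $L_0/L$ be the maximal unramified subextension of $M/L$. Write the expansion of $\pi_L$ in $M$ as $\pi_L=g(\pi_M)$, with $g\in\cO_{L_0}[[T]]$. By Weierstrass preparation, $g-\pi_L$ is a unit times the minimal polynomial of $\pi_M$ over $L_0$. Therefore $g'(\pi_M)$ generates $\mathfrak{D}_{M/L}$. Since $\theta_M(\pi_L)=\pi_Mg'(\pi_M)$, we get $v(h)=\delta(M/L)$. The second assertion follows by applying (i), for $M$, to the expansion of $x$ in $L$.

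(iii) Let $w=\sum_{p\mid n}[x_n^{1/p}]\pi_L^{n/p}$ and $x'=\sum_{p\nmid n}[x_n]\pi_L^n$. Then $x=w^p+x'+O(s+1)$ and $\theta_Lx=\theta_Lx'+O(s+1)$. As $v(\theta_Lx')=v(x')$, we conclude that $v(x')\geq s'$.
\end{proof}

\begin{corollary}\label{gain}
Let $x\in U_L^s$, and suppose that $\delta=\delta(M/L)$ is at most $1-s/p^*$. Then $x\in U_M^{s+\delta}(M^\times)^p$.
\end{corollary}

\begin{proof}
By Lemma \ref{theta} (ii) and (iii), we have $x=1+w^p+O(s+\delta)$ for some $w\in I_M^{s/p}$. Now $(1+w)^p=1+w^p+O(1+s/p)$, and $1+s/p\geq s+\delta$.
\end{proof}

\subsection{Artin-Schreier Equations in Characteristic Zero}

The next lemma goes back to MacKenzie and Whaples \cite{mw}.

\begin{lemma}\label{AS}
Let $0<\epsilon<1$, let $u\in I_L^{-\epsilon}$, and let $z$ be a root of $f(T)=T^p-T-u$. Then:
\begin{itemize}
\item[(i)] $v(z)\geq-\epsilon/p$, the extension $L(z)/L$ is Galois of degree $1$ or $p$, and every conjugate of $z$ has the form $z+n+O(1-\epsilon)$ with $n\in\Z$.
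\item[(ii)] $\delta(L(z)/L)\leq\epsilon$.
\item[(iii)] If $u=\pi_L^{-i}$ with $i>0$ prime to $p$, then $L(z)/L$ is totally ramified of degree $p$, and $\delta(L(z)/L)=iv(\pi_L)/p^*$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $v(z)$ is clear. It implies that $f(z+T)-(T^p-T)$ has coefficients $O(1-\epsilon)$. By Hensel's Lemma, $f$ splits over $L(z)$ and its roots have the stated form. The Galois group embeds in $\F_p$ by $\sigma\mapsto\overline{\sigma z-z}$, which proves (i).

If the degree is $p$, Newton's identities give $\Tr(z^j)=0$ for $0<j<p-1$, and $\Tr(z^{p-1})=p-1$. So (ii) follows from Lemma \ref{trace} (i). In (iii) we have $v(z)=v(u)/p$, so the valuations of $1,z,\ldots,z^{p-1}$ are distinct modulo $v(L^\times)$. By Lemma \ref{trace}, $\delta(L(z)/L)$ is then the least of the numbers $v(\Tr z^j)-v(z^j)$ for $0\leq j<p$, which is $-(p-1)v(z)$.
\end{proof}

\begin{proposition}\label{chain}
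Let $0<\gamma<1$.
\begin{itemize}
\item[(i)] Every $L$ has an extension $M$ with $\gamma/4\leq\delta(M/L)\leq\gamma$.
\item[(ii)] Suppose that $v(\pi_L)\leq\gamma/4$, and let $L'/L$ be finite. Then $L$ and $L'$ are joined by a finite chain of finite extensions of $L$, in which any two consecutive fields form an extension, in one order or the other, with logarithmic different at most $\gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) After a tame extension we may assume that $v(\pi_L)\leq\gamma/4$. Choose $i$ prime to $p$ with $\gamma/2\leq iv(\pi_L)\leq\gamma$, and apply Lemma \ref{AS} (iii).

(ii) Repeating this construction gives a tower $L=L_0\subset L_1\subset\cdots$ of Artin-Schreier extensions with $\gamma/4\leq\delta(L_{n+1}/L_n)\leq\gamma$. Let $L'_n=L'L_n$. By Lemma \ref{AS} (ii) we also have $\delta(L'_{n+1}/L'_n)\leq\gamma$.

The valuations of the differents of the $L_n$ are unbounded. By \S 2 of \cite{cg}, this implies that $L_\infty=\bigcup_nL_n$ is deeply ramified, which means that the trace from any finite extension of $L_\infty$ maps the maximal ideal onto the maximal ideal. In particular, for large $n$ the element $\pi_L$ is the trace from $L'_n$ to $L_n$ of an integral element. Lemma \ref{trace} (i) then gives $\delta(L'_n/L_n)\leq\gamma$, and $L_0,\ldots,L_n,L'_n,\ldots,L'_0$ is the desired chain.
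\end{proof}

\section{Mackey Products of Unit Groups}

\subsection{Definitions and Basic Properties}

A Mackey functor $\cF$ over $K$ assigns an abelian group to every finite $L/K$, and a restriction $j^*$ and a transfer $j_*$ to every $K$-embedding $j:L\rightarrow M$. All of our Mackey functors are subquotients of functors $L\mapsto H^i(L,V)$, for a Galois module $V$, with the usual restriction and corestriction. In particular $j_*j^*=[M:L]$.

\begin{definition}
The \textit{Mackey product} $P(K;\cF_1,\ldots,\cF_r)$ is the abelian group generated by multilinear symbols $\{x_1,\ldots,x_r\}_L$, with $x_i\in\cF_i(L)$, subject to the projection formula
\begin{equation}\label{projection}
\{x_1,\ldots,j_*x_i,\ldots,x_r\}_L=\{j^*x_1,\ldots,x_i,\ldots,j^*x_r\}_M
\end{equation}
for every $K$-embedding $j:L\rightarrow M$ and every $i$. A \textit{character} is a homomorphism $\chi$ from this group to $\F_p$. We write $\chi_L(x_1,\ldots,x_r)$ for its value on a symbol.
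\end{definition}

By (\ref{projection}), symbols are invariant under $K$-isomorphisms, and restricting all entries of a symbol from $L$ to $M$ multiplies it by $[M:L]$.

\begin{lemma}\label{formal}
The Mackey product has the following properties:
\begin{itemize}
\item[(i)] It is symmetric, and right exact in each variable.
\item[(ii)] The cokernel of the natural map $P(K';\cF_1,\ldots,\cF_r)\rightarrow P(K;\cF_1,\ldots,\cF_r)$ is killed by $[K':K]$, for any finite $K'/K$.
\item[(iii)] If $P(L;\cF_1,\cF_2)=0$ for all $L$, then $P(K;\cF_1,\ldots,\cF_r)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definition. For (ii), write $L\otimes_KK'$ as a product of fields, and add up the restrictions of a symbol over $L$ to these fields. For (iii), fix $x_i\in\cF_i(L)$ for $i\geq3$. Appending their restrictions to a symbol defines a homomorphism $P(L;\cF_1,\cF_2)\rightarrow P(K;\cF_1,\ldots,\cF_r)$, and every symbol is in the image of such a map.
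\end{proof}

For $0\leq a<p^*$, let $\cU^a(L)$ be the image of $\bigcup_{s>a}U_L^s$ in $L^\times/p$. This defines a Mackey subfunctor of $\G_m/p$. The rest of the section is devoted to products of these functors.

\subsection{Vanishing for Three or More Factors}

Let $\chi$ be a character of $P(K;\cU^{a_1},\ldots,\cU^{a_r})$, where $r\geq2$. We call a tuple $(s_1,\ldots,s_r)$ of real numbers \textit{active} if $s_i>a_i$ for all $i$, and $\chi_L$ is non-zero on $U_L^{s_1}\times\cdots\times U_L^{s_r}$ for some $L$. This forces $s_i\leq p^*$ for all $i$. The \textit{conductor} $c(\chi)$ is the supremum of $s_1+\cdots+s_r$ over all active tuples. If $\chi\neq0$, then $\sum a_i<c(\chi)\leq rp^*$.

\begin{lemma}\label{move}
Let $(s_1,\ldots,s_r)$ be active, and suppose that $s_i>a_i+2\gamma$ for some $i$ and some $0<\gamma<1$. Then:
\begin{itemize}
\item[(i)] $1-s_j/p^*>\gamma$ for all $j\neq i$.
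\item[(ii)] For some $\delta\in[\gamma/4,\gamma]$, the tuple obtained by subtracting $\delta$ from $s_i$ and adding $\delta$ to every other entry is active.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $x_j\in U_L^{s_j}$ with $\chi_L(x_1,\ldots,x_r)\neq0$. Let $M/L$ be any extension with $\delta=\delta(M/L)\leq\gamma$. By Lemma \ref{trace} (iii), $x_i$ is the norm of some $x_i'\in U_M^{s_i-\delta}$, and so $\chi_M(x_1,\ldots,x_i',\ldots,x_r)\neq0$. In particular no $x_j$ with $j\neq i$ is a $p^{th}$ power in $M$, and (i) follows from Lemma \ref{kill}. For (ii), choose $M$ by Proposition \ref{chain} (i), and apply Corollary \ref{gain} to the $x_j$ with $j\neq i$.
\end{proof}

\begin{theorem}\label{three}
If $r\geq3$, then $P(K;\cU^{a_1},\ldots,\cU^{a_r})=0$. If $r=2$, then every character has conductor less than $2p^*$.
\end{theorem}

\begin{proof}
The product is an $\F_p$-vector space, so it vanishes if all of its characters do. Let $\chi$ be a non-zero character, and choose $0<\gamma<1$ with $(2r+1)\gamma<c(\chi)-\sum a_i$. Every active tuple with sum greater than $c(\chi)-\gamma/4$ satisfies the hypothesis of Lemma \ref{move}. If $r\geq3$, part (ii) of the lemma increases this sum by $(r-2)\delta\geq\gamma/4$, which contradicts the definition of $c(\chi)$. If $r=2$, part (i) shows that the sum is at most $(2-\gamma)p^*$.
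\end{proof}

\subsection{Pairings and Differentials}\label{pairings}

We now consider $P(K;\cU^a,\cU^b)$. Fix a real number $c$ with $a+b<c<2p^*$. Choose $s_0\in(a,p^*)$ and $t_0\in(b,p^*)$ with $s_0+t_0=c$, and choose $\kappa>0$ such that
\begin{equation}\label{kappa}
10\kappa<\min\left(s_0-a,\ t_0-b,\ 1-s_0/p^*,\ 1-t_0/p^*\right).
\end{equation}
Put $\eta=\kappa/(20p)$, and call a field $L$ \textit{fine} if $v(\pi_L)\leq\eta/(16p)$. These choices depend only on $p$, $a$, $b$ and $c$. Extensions of fine fields are fine.

Let $\chi$ be a character with $c(\chi)\leq c$. For $x\in I_L^{s_0-\kappa}$ and $y\in I_L^{t_0-\kappa}$, define
$$
\langle x,y\rangle_L=\chi_L(1+x,1+y).
$$

\begin{lemma}\label{rules}
For arguments in this range, the following hold:
\begin{itemize}
\item[(i)] $\langle x,y\rangle_L=0$ if $v(x)+v(y)>c$.
\item[(ii)] The pairing is additive in each variable, and invariant under $K$-automorphisms.
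\item[(iii)] $\langle x,y\rangle_L=0$ if $x$ or $y$ is a $p^{th}$ power in $L$.
\item[(iv)] $\langle x,y\rangle_M=\langle\Tr_{M/L}x,y\rangle_L$ if $y\in L$, and $\langle x,y\rangle_M=\langle x,\Tr_{M/L}y\rangle_L$ if $x\in L$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the definition of the conductor. It shows that $\chi_L(-,1+y)$ kills $1+x'$ whenever $v(x')>s_0+\kappa$. The remaining assertions about the first variable follow from (\ref{projection}) and the formulas
\begin{align*}
(1+x)(1+x')&=1+x+x'+O(2s_0-2\kappa),\\
(1+w)^p&=1+w^p+O(1+(s_0-\kappa)/p),\\
\Nm(1+x)&=1+\Tr x+O(2s_0-2\kappa),
\end{align*}
because the three error terms have valuation greater than $s_0+\kappa$, by (\ref{kappa}). The second variable is treated in the same way.
\end{proof}

Since $\kappa<1/10$, the value of the pairing does not change if we add $O(s_0+1/2)$ to the first argument, or $O(t_0+1/2)$ to the second. The next proposition is the main step of the proof.

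\begin{proposition}\label{key}
Let $L$ be fine, and let $x_1,x_2\in I_L^{s_0-\eta}$ and $y_1,y_2\in I_L^{t_0-\eta}$. If $y_1\theta_Lx_1+y_2\theta_Lx_2=0$, then $\langle x_1,y_1\rangle_L+\langle x_2,y_2\rangle_L=0$.
\end{proposition}

\begin{proof}
Choose $\beta\in L$ with $v(\beta^p)=s_0+\omega$ and $4\eta\leq\omega\leq5\eta$. Put $\epsilon=\omega+\eta$ and $u_i=x_i/\beta^p$, so that $u_i=O(-\epsilon)$. Let $z_i$ be a root of $T^p-T-u_i$, and let $M=L(z_1,z_2)$. By Lemma \ref{AS}, this is a Galois extension of $L$, we have $v(z_i)\geq-\epsilon/p$, and $\delta=\delta(M/L)$ is at most $2\epsilon\leq12\eta$. Choose $\tau\in M$ with $\Tr\tau=1$ and $v(\tau)=-\delta$.

We have $(p+1)\delta<\kappa$, which ensures that all of the pairings below are defined. If we put $t_1=t_0-\eta-\epsilon/p$, then $v(y_iz_i)\geq t_1$, and
\begin{equation}\label{slack}
v(\beta^p)+t_1\geq c+(\omega-3\eta)/2>c .
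\end{equation}

We first claim that
\begin{equation}\label{lift}
\langle x_i,y_i\rangle_L=\langle\beta^p\tau,\ y_iz_i\rangle_M .
\end{equation}
Fix $i$ and drop it from the notation. For $\sigma\in\Gal(M/L)$, write $\sigma z=z+n_\sigma+O(1-\epsilon)$ with $n_\sigma\in\Z$. Since $\sum_\sigma\sigma^{-1}\tau=1$, parts (ii) and (iii) of Lemma \ref{rules} give
\begin{align*}
0=\langle(\beta\tau)^p,\ yz\rangle_M
&=\sum_\sigma\langle\beta^p\tau^p\,\sigma^{-1}\tau,\ yz\rangle_M
=\sum_\sigma\langle\beta^p\tau(\sigma\tau)^p,\ y\,\sigma z\rangle_M\\
&=\Big\langle\beta^p\tau\sum_\sigma(\sigma\tau)^p,\ yz\Big\rangle_M
+\Big\langle\beta^p\tau\sum_\sigma n_\sigma(\sigma\tau)^p,\ y\Big\rangle_M .
\end{align*}
Let $m=\Tr(z\tau)$, so that $m=O(-\epsilon/p)$ by Lemma \ref{trace} (i). Then $\sum_\sigma n_\sigma\,\sigma\tau=m-z+O(1-\epsilon-\delta)$. Raising this identity and $\sum_\sigma\sigma\tau=1$ to the $p^{th}$ power, and using $z^p=z+u$, we obtain
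$$
\sum_\sigma(\sigma\tau)^p=1+O(1-\kappa)
\qquad\text{and}\qquad
\sum_\sigma n_\sigma(\sigma\tau)^p=m^p-z-u+O(1-\kappa).
$$
After multiplication by $\beta^p\tau$ the error terms are $O(s_0+1/2)$. Hence, by Lemma \ref{rules} (iv),
$$
0=\langle\beta^p\tau,\ yz\rangle_M+\langle(\beta m)^p-\beta^pm-x,\ y\rangle_L .
$$
The term $(\beta m)^p$ pairs to zero with $y$ because it is a $p^{th}$ power, and $\beta^pm$ does so by (\ref{slack}). This proves (\ref{lift}).

It remains to show that $\langle\beta^p\tau,Y\rangle_M=0$, where $Y=y_1z_1+y_2z_2$. Let $h=\theta_M(\pi_L)/\pi_L$. Applying Lemma \ref{theta} (i) and (ii) to $z_i=z_i^p-\beta^{-p}x_i$ and to $y_i$, we find that
$$
\theta_Mz_i=-h\beta^{-p}\theta_Lx_i+O(1-\epsilon)
\qquad\text{and}\qquad
z_i\,\theta_My_i=O(t_1+\delta).
$$
Therefore
$$
\theta_MY=-h\beta^{-p}(y_1\theta_Lx_1+y_2\theta_Lx_2)+O(t_1+\delta)=O(t_1+\delta).
$$
By Lemma \ref{theta} (iii), we can write $Y=w^p+Y'$ with $w^p\in I_M^{t_1}$ and $Y'\in I_M^{t_1+\delta}$. The first term pairs to zero with $\beta^p\tau$ because it is a $p^{th}$ power. So does the second, since $v(\beta^p\tau)+v(Y')\geq v(\beta^p)+t_1>c$.
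\end{proof}

For every fine field $L$, choose $x_L=\pi_L^i$ with $i$ prime to $p$ and $s_0-\eta/2\leq v(x_L)\leq s_0$. Then $\theta_Lx_L=ix_L$ has the same valuation as $x_L$, and we may define a homomorphism
$$
\phi_L:I_L^{c-\eta}\rightarrow\F_p,\qquad \phi_L(w)=\langle x_L,\ w/\theta_Lx_L\rangle_L .
$$
It kills all elements of valuation greater than $c$. Proposition \ref{key}, applied to the pairs $(x,y)$ and $(x_L,-y\theta_Lx/\theta_Lx_L)$, shows that
\begin{equation}\label{form}
\langle x,y\rangle_L=\phi_L(y\,\theta_Lx)\qquad\text{for all } x\in I_L^{s_0-\eta/2},\ y\in I_L^{t_0-\eta/2}.
\end{equation}

\subsection{Finiteness for Two Factors}

We keep the notation of \S\ref{pairings}.

\begin{lemma}\label{independent}
Let $\rho\geq c-\eta/4$. If $\phi_L$ is non-zero on $I_L^\rho$ for one fine field $L$, then this is true for every fine field.
\end{lemma}

\begin{proof}
Any two fine fields have a common extension. By Proposition \ref{chain} (ii), it therefore suffices to compare two fine fields $L\subseteq M$ with $\delta(M/L)\leq\eta/4$. Let $h=\theta_M(\pi_L)/\pi_L$, let $w\in I_M^\rho$, and put $y=w/(h\theta_Lx_L)$. Then $y\in I_M^{t_0-\eta/2}$, and Lemma \ref{theta} (ii) shows that $y\theta_Mx_L-w$ has valuation greater than $c$. Using (\ref{form}) for $M$, we obtain
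$$
\phi_M(w)=\langle x_L,y\rangle_M=\langle x_L,\Tr y\rangle_L=\phi_L(\Tr(w/h)).
$$
Since $v(h)=\delta(M/L)$, Lemma \ref{trace} shows that $w\mapsto\Tr(w/h)$ maps $I_M^\rho$ into $I_L^\rho$, and that multiplication by $h\tau$ is a section. Hence $\phi_M(I_M^\rho)=\phi_L(I_L^\rho)$.
\end{proof}

\begin{proposition}\label{attained}
If $c(\chi)=c$, then $\phi_L$ is non-zero on $I_L^c$ for every fine field $L$.
\end{proposition}

\begin{proof}
Let $c-\eta/4\leq\rho<c$, and choose an active pair $(s,t)$ with $s+t\geq\rho$. If $s<s_0$, then $t>t_0-\eta/4$, so we may apply Lemma \ref{move} (ii) with $\gamma=\eta/4$ to increase $s$ without changing $s+t$. After finitely many steps we have $s_0\leq s<s_0+\eta/4$. If instead $s\geq s_0$ and $t<t_0$, we increase $t$ in the same way. In every case we may assume that $s\geq s_0-\eta/2$ and $t\geq t_0-\eta/2$.

Choose $x\in I_M^s$ and $y\in I_M^t$ with $\langle x,y\rangle_M\neq0$. Replacing $M$ by a totally ramified extension of large degree prime to $p$, we may assume that it is fine. By (\ref{form}), $\phi_M$ is non-zero on $I_M^\rho$, and Lemma \ref{independent} shows that $\phi_L$ is non-zero on $I_L^\rho$. This holds for all $\rho<c$ close to $c$, and for $\rho$ close enough we have $I_L^\rho=I_L^c$.
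\end{proof}

\begin{theorem}\label{two}
For $0\leq a,b<p^*$, the $\F_p$-vector space $P(K;\cU^a,\cU^b)$ has dimension at most $4[K:\Q_p]$.
\end{theorem}

\begin{proof}
Let $\chi$ be a non-zero character, and let $c=c(\chi)$. By Theorem \ref{three} we have $a+b<c<2p^*$, so the above results apply. Since $\phi_L$ kills the elements of valuation greater than $c$, Proposition \ref{attained} shows that $c\in v(L^\times)$ for every fine $L$. Taking $L=K(\pi_K^{1/n})$ for two large coprime values of $n$, we see that $c\in v(K^\times)$. If $e$ and $f$ are the ramification index and residue degree of $K/\Q_p$, this leaves at most $2p^*e\leq4e$ possible conductors.

Filter the space of characters by the conductor. For each possible value $c$, fix a fine field $L$ which is totally ramified over $K$. The map $\chi\mapsto\phi_L|_{I_L^c}$ is linear on the characters of conductor at most $c$. By Proposition \ref{attained}, it embeds the corresponding graded piece in the dual of $I_L^c/\pi_LI_L^c$, which has dimension $f$. So the space of characters has dimension at most $4ef$.
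\end{proof}

\section{Abelian Varieties with Split Semistable Reduction}

We now reduce Theorem \ref{main} to Theorems \ref{three} and \ref{two}.

\subsection{A Filtration on $A/\ell$}

Let $\ell$ be a prime, and suppose that $K$ contains the $\ell^{th}$ roots of unity; we identify $\mu_\ell$ with $\Z/\ell$. Define two Mackey functors by
$$
\cZ(L)=(L^\times/\cO_L^\times)/\ell\qquad\text{and}\qquad \cE(L)=H^1_{ur}(L,\Z/\ell)\subseteq L^\times/\ell .
$$
Each group is identified with $\Z/\ell$, by the normalized valuation and by evaluation at Frobenius respectively. Let $M/L$ have ramification index $e$ and residue degree $f$. On $\cZ$, restriction is multiplication by $e$ and transfer is multiplication by $f$. On $\cE$ the roles of $e$ and $f$ are reversed.

We call a Mackey functor \textit{elementary} if it is $\cZ$ or $\cE$, or if $\ell=p$ and it is one of the $\cU^a$.

\begin{proposition}\label{filtration}
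Let $A/K$ have split semistable reduction, and let $\ell$ be a prime. Over some finite extension of $K$ of degree prime to $\ell$, the Mackey functor $L\mapsto A(L)/\ell$ has a finite filtration whose graded pieces are quotients of elementary functors.
\end{proposition}

\begin{proof}
We may assume that $\mu_\ell\subset K$. Raynaud's uniformization (see \cite{bl}) gives an isomorphism of Galois modules $A(\bar{K})=G(\bar{K})/\Lambda$. Here $G$ is an extension of an abelian variety $B$ with good reduction by a split torus, and $\Lambda$ is a lattice with trivial Galois action. The maps $G(L)\rightarrow A(L)$ and $G(L)\rightarrow B(L)$ are surjective, since $H^1(L,\Z)$ and $H^1(L,\G_m)$ vanish. So it suffices to treat $\G_m/\ell$ and $B/\ell$. The first is an extension of $\cZ$ by $\cE$ if $\ell\neq p$, and by $\cU^0$ if $\ell=p$.

For the second we use the following facts about a finite flat commutative group scheme $N$ over $\cO_K$, from Chapter III, \S 1 of \cite{milne}. The flat cohomology group $H^2(\cO_L,N)$ vanishes, and $H^1(\cO_L,N)$ is a subgroup of $H^1(L,N)$. Under Tate duality this subgroup is the exact annihilator of the corresponding subgroup for the Cartier dual, so it is stable under corestriction as well as restriction. Thus $L\mapsto H^1(\cO_L,N)$ is a Mackey functor, and it is right exact in $N$.

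Let $\mathcal{B}$ be the abelian scheme extending $B$. Lang's theorem gives $B(L)/\ell=H^1(\cO_L,\mathcal{B}[\ell])$. After an extension of degree prime to $\ell$, the Galois group acts on $B[\ell]$ through an $\ell$-group, and so preserves a full flag with trivial action on the quotients. Taking schematic closures, we are reduced to the functor $H^1(\cO_L,N)$, where $N$ has generic fiber $\mu_\ell$. If $N$ is \'etale, this functor is $\cE$.

Otherwise $\ell=p$. For non-zero $\lambda\in\cO_K$, let $\mathcal{G}^{(\lambda)}=\Spec\cO_K[T,(1+\lambda T)^{-1}]$, the smooth model of $\G_m$ with coordinate $1+\lambda T$ (see \cite{sos}). By the classification of Tate and Oort \cite{tateoort}, $N$ is the kernel of the $p^{th}$ power isogeny $\mathcal{G}^{(\lambda)}\rightarrow\mathcal{G}^{(\lambda^p)}$, for some $\lambda$ with $a=v(\lambda^p)<p^*$. Applying Lang's theorem to $\mathcal{G}^{(\lambda)}$, we see that $H^1(\cO_L,N)$ is the image in $L^\times/p$ of the units of the form $1+\lambda^py$ with $y\in\cO_L$. If $y'\in\cO_L$ lifts the $p^{th}$ root of the residue of $y$, then $1+\lambda^py-(1+\lambda y')^p$ has valuation greater than $a$. So this image is $\cU^a(L)$.
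\end{proof}

\subsection{The Finiteness Theorem}

\begin{proposition}\label{elementary}
The Mackey product of two elementary functors is finite, and the Mackey product of three or more is zero.
\end{proposition}

\begin{proof}
We first show that the products of the four pairs $(\cE,\cE)$, $(\cE,\cU^a)$, $(\cZ,\cZ)$ and $(\cU^a,\cZ)$ vanish, over any finite extension of $K$. By (\ref{projection}), a symbol over $L$ is zero if its first entry dies in an extension from which the second entry is a transfer. For the first two pairs we use the unramified extension of degree $\ell$, and for the third a totally ramified extension of degree $\ell$.

For the fourth, we may replace $L$ by an extension of degree prime to $p$, and so assume that $a<iv(\pi_L)<p^*$ for some $i$ prime to $p$. Then $1+\pi_L^i$ defines a class of $\cU^a(L)$ outside $\cE(L)$, so $\cU^a(L)$ is generated by such classes. Each of them dies in a totally ramified extension of degree $p$, from which the transfer on $\cZ$ is surjective.

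For the pair $(\cE,\cZ)$, formula (\ref{projection}) gives $\{1,1\}_M=\{1,1\}_L$ whenever $M/L$ is unramified or totally ramified. So this product is cyclic. The remaining pairs are $(\cU^a,\cU^b)$, whose products are finite by Theorem \ref{two}.

A list of three or more elementary functors either contains one of the four vanishing pairs, or consists of functors $\cU^{a_i}$. Its product is zero by Lemma \ref{formal} (iii) in the first case, and by Theorem \ref{three} in the second.
\end{proof}

\begin{theorem}\label{main}
Let $A_1,\ldots,A_r$ be abelian varieties over $K$ with split semistable reduction. If $r=2$, then $P(K;A_1,A_2)/n$ is finite for all $n\geq 1$. If $r\geq 3$, then $P(K;A_1,\ldots,A_r)$ is divisible.
\end{theorem}

\begin{proof}
It suffices to show, for every prime $\ell$, that
$$
P(K;A_1,\ldots,A_r)/\ell=P(K;A_1/\ell,\ldots,A_r/\ell)
$$
is finite for $r=2$ and zero for $r\geq3$. By Lemma \ref{formal} (ii) we may replace $K$ by an extension of degree prime to $\ell$, and so assume that every $A_i/\ell$ has a filtration as in Proposition \ref{filtration}. By right exactness, our group then has a finite filtration whose graded pieces are quotients of products of $r$ elementary functors. We conclude by Proposition \ref{elementary}.
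\end{proof}

\begin{corollary}
Let $X$ be a product of smooth, projective, geometrically connected curves over $K$, each of which has a rational point and a Jacobian with split semistable reduction. Then $\CH_0(X)/n$ is finite for all $n\geq1$.
\end{corollary}

\begin{proof}
In (\ref{decomposition}), the summands with $r=1$ are the groups $J_i(K)$, which are finite modulo $n$. The summands with $r\geq2$ are quotients of the groups of Theorem \ref{main}.
\end{proof}

\section{Abelian Varieties with Non-split Reduction}

\subsection{An Infinite Family of Characters}

Let $E/K$ be the Tate curve with parameter $q=\pi_K$, so that $E(L)=L^\times/q^\Z$. Let $K'/K$ be the unramified extension of degree $p$, let $R$ be the Weil restriction of $E_{K'}$ to $K$, and define
$$
A=\ker(\Tr:R\rightarrow E).
$$
Over $K'$ this is the kernel of the sum map $E^p\rightarrow E$. So $A$ is an abelian variety of dimension $p-1$ with semistable reduction.

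We define homomorphisms $\psi_L:A(L)\rightarrow\F_p$ as follows. If $L$ contains a copy of $K'$, let $\psi_L=0$. Otherwise $L'=L\otimes_KK'$ is a field, and a point of $A(L)\subseteq E(L')$ is represented by an element $x\in L'^\times$ with $\Nm_{L'/L}x=q^n$ for some $n$. We let $\psi_L(x)$ be the class of $n$, which is well defined because $\Nm_{L'/L}q=q^p$.

\begin{lemma}\label{psi}
Let $j:L\rightarrow M$ be a $K$-embedding.
\begin{itemize}
\item[(i)] If $L$ does not contain $K'$, then $\psi_L\neq0$ if and only if $p$ divides $[L:K]$.
\item[(ii)] If $M$ does not contain $K'$, then $\psi_M\circ j^*=\psi_L$.
\item[(iii)] In all cases $\psi_L\circ j_*=[M:L]\,\psi_M$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the residue degree of $L/K$ is prime to $p$. Since $L'/L$ is unramified of degree $p$, the element $q^n$ is a norm if and only if $p$ divides $n[L:K]$. Part (ii) is clear.

If $M$ does not contain $K'$, then (iii) follows from the transitivity of norms, and if $L$ contains $K'$ both sides are zero. Suppose finally that $M$ contains $K'$ and $L$ does not. A generator $\sigma$ of $\Gal(K'/K)$ acts on $R$, and over $M$ it permutes the factors of $E^p$ cyclically. Hence $A(M)=(\sigma-1)R(M)$, and $j_*A(M)\subseteq(\sigma-1)E(L')$. The points of this last group are represented by elements of norm $1$, so both sides are again zero.
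\end{proof}

\begin{theorem}\label{infinite}
For all $r\geq2$, the $r$-fold product $P(K;A,\ldots,A)/p$ is infinite.
\end{theorem}

\begin{proof}
Let $d>0$. If $\delta(L/K)=d$, then $p$ divides $[L:K]$, and we let $w_d(L)\in\F_p$ be the class of $[L:K]/p$. For all other $L$ we put $w_d(L)=0$. Whenever $p$ divides $[L:K]$, we have
\begin{equation}\label{weight}
w_d(M)=[M:L]\,w_d(L).
\end{equation}
Indeed, if $p$ divides $[M:L]$ then both sides are zero, and otherwise $M/L$ is tame and $\delta(M/K)=\delta(L/K)$.

We claim that
$$
\chi^d_L(x_1,\ldots,x_r)=w_d(L)\,\psi_L(x_1)\cdots\psi_L(x_r)
$$
defines a character. By symmetry and Lemma \ref{psi} (iii), we must check that
$$
[M:L]\,w_d(L)\,\psi_M(x_1)\prod_{i\geq2}\psi_L(x_i)=w_d(M)\,\psi_M(x_1)\prod_{i\geq2}\psi_M(j^*x_i)
$$
for $x_1\in A(M)$ and $x_2,\ldots,x_r\in A(L)$. If $M$ contains $K'$, both sides vanish. If not, the two products agree by Lemma \ref{psi} (ii). They vanish when $[L:K]$ is prime to $p$, by Lemma \ref{psi} (i) and the assumption $r\geq2$. In the remaining case the identity follows from (\ref{weight}).

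For $m>1$ prime to $p$, let $L_m=K(q^{1/m},z)$, where $z^p-z=q^{-1/m}$. By Lemma \ref{AS} (iii), this is a totally ramified extension of degree $pm$, with logarithmic different $d_m=v(q)/(mp^*)$. Choose $x\in A(L_m)$ with $\psi_{L_m}(x)=1$. Then $\chi^d$ is non-zero on $\{x,\ldots,x\}_{L_m}$ exactly when $d=d_m$. As the $d_m$ are distinct, these symbols are linearly independent modulo $p$.
\end{proof}

\subsection{Comparison with Somekawa's $K$-group}

\begin{corollary}
Let $p=2$, so that $A$ is an elliptic curve with non-split multiplicative reduction. Then the surjection $P(K;A,A)/2\rightarrow S(K;A,A)/2$ has infinite kernel.
\end{corollary}

\begin{proof}
By Theorem \ref{infinite}, it suffices to show that $S(K;A,A)/2$ is finite. The curve $A$ has split multiplicative reduction over $K'$, so by the theorem of Raskind and Spiess \cite{rs}, $S(K';A,A)$ is the direct sum of a finite group and a divisible group. By Lemma \ref{formal} (ii), the map from this group to $S(K;A,A)$ has cokernel killed by $2$. Hence $S(K;A,A)=D\oplus T$, where $D$ is divisible and $T$ has finite exponent.

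By (\ref{decomposition}), $T$ is a subgroup of $\CH^2(A\times A)$. The $n$-torsion of $\CH^2$ of a smooth, projective variety over a $p$-adic field is finite for all $n$, by \cite{ctss}. So $T[2]$ is finite, and therefore the $2$-primary part of $T$ is finite.
\end{proof}

\end{document}
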